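\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathcal N}
\newcommand{\GG}{\mathcal G}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\ind}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}
\title{The Threshold for Poisson Statistics in the Spectrum of Wigner Random Matrices with Cauchy Entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We locate the mobility edge of real symmetric Wigner matrices with Cauchy entries. In the natural normalization it is $E_c=\frac{3\sqrt3}{2\pi}\log n$. At energies of order $\log n$ above $E_c$, the eigenvalues have Poisson statistics and each eigenvector lives on two coordinates. At such energies $E$ below $E_c$, the eigenvalues repel and each eigenvector occupies $n^{1-E/E_c+o(1)}$ coordinates.
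\end{abstract}

\section{Introduction and Formulation of Results.}

This paper determines how far into the spectrum the Poisson statistics of the largest eigenvalues extend when the entries of a Wigner matrix are Cauchy. A real symmetric Wigner matrix is an $n\times n$ symmetric matrix $A=(a_{ij})$ whose entries on and above the diagonal are i.i.d. It has heavy tails of index $\alpha$ if $\PP(|a_{ij}|>t)$ is regularly varying with exponent $-\alpha$. For $0<\alpha<2$ one speaks of L\'evy matrices.

Soshnikov \cite{So} proved that any fixed number of the largest eigenvalues of a L\'evy matrix are asymptotic to the largest of the $|a_{ij}|$, and therefore have Poisson statistics. The reason is that a very large entry $a_{ij}$ makes $(e_i\pm e_j)/\sqrt2$ an approximate eigenvector. Soshnikov and Fyodorov \cite{SF} studied the largest singular values of Cauchy matrices. Auffinger, Ben Arous and P\'ech\'e \cite{ABP} extended the Poisson law to $\alpha<4$, and Ben Arous and Guionnet \cite{BAG} found the limiting spectral distribution.

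The question of where this localized picture ends goes back to Cizeau and Bouchaud \cite{CB}. In the form given by Tarquini, Biroli and Tarzia \cite{TBT}, the prediction for $n^{-1/\alpha}A$ is as follows. For $\alpha>1$ all finite energies are delocalized and have the statistics of the Gaussian Orthogonal Ensemble (GOE). For $\alpha<1$ a finite mobility edge separates GOE statistics from Poisson statistics, and this edge diverges as $\alpha\uparrow1$. Bordenave and Guionnet \cite{BG1,BG2} proved partial localization and delocalization. Aggarwal, Lopatto and Yau \cite{ALY} proved GOE statistics at nonzero energies for $1<\alpha<2$, and at small energies for almost all $\alpha$. Aggarwal, Bordenave and Lopatto \cite{ABL} established the mobility edge for $\alpha<1$ close to $0$ or to $1$. Their theorem concerns the resolvent when first $n\to\infty$ and then the spectral parameter approaches the real axis. It does not describe individual eigenvectors or level spacings.

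None of these results locates a transition in the borderline case $\alpha=1$. This is the case produced by dipolar interactions in three dimensions, and Monthus \cite{Mo} singled it out as critical by a perturbative argument. We show that it has a sharp transition at an energy of order $\log n$, and we compute that energy.

From now on the $a_{ij}$ have the density $1/(\pi(1+t^2))$, and
\[
H=(h_{ij})=\frac{\pi}{2n}A ,\qquad\text{so that}\qquad \PP(|h_{ij}|>t)\sim\frac1{nt}\quad(nt\to\infty).
\]
Let $E=E_n$ be any sequence with $E/\log n\to x\in(0,\infty)$. The mean spacing of the eigenvalues $\lambda_i$ of $H$ near $E$ turns out to be $\Delta=2E^2/n$. We put
\[
\xi_n=\sum_{i=1}^n\delta_{(\lambda_i-E)/\Delta},\qquad x_c=\frac{3\sqrt3}{2\pi},\qquad \theta=\frac{x}{x_c}.
\]
Our results are the following three theorems. No average over the energy is taken.

\begin{theorem}\label{th1}
Let $x>x_c$. Then $\xi_n$ converges in distribution to the Poisson point process of intensity one. For all $R,\varepsilon>0$, with probability tending to one, every unit eigenvector of $H$ whose eigenvalue satisfies $|\lambda-E|\le R\Delta$ is within distance $\varepsilon$ of a vector $\pm(e_i\pm e_j)/\sqrt2$ with $i\ne j$.
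\end{theorem}

{\bf Remark 1.} The number of eigenvalues above $E$ is $(1+o(1))n/(2E)$ in probability. Indeed, the entries below $\varepsilon E$ in modulus form a matrix with mean square Hilbert--Schmidt norm $O(\varepsilon nE)$, and the other entries form a matching once $o(n/E)$ rows and columns are deleted. So the threshold lies at the eigenvalue of rank
\[
\Bigl(\frac{\pi}{3\sqrt3}+o(1)\Bigr)\frac{n}{\log n}.
\]

Both conclusions of Theorem \ref{th1} fail as soon as $x<x_c$. The eigenvectors then have the fractal dimension $1-x/x_c$.

\begin{theorem}\label{th2}
Let $x<x_c$ and $R,\varepsilon>0$. With probability tending to one there is a set $\Lambda$ of at most $n^{1-\theta+\varepsilon}$ indices such that every unit eigenvector $v$ whose eigenvalue satisfies $|\lambda-E|\le R\Delta$ obeys
\[
\max_j v_j^2\le n^{-(1-\theta)+\varepsilon},\qquad \sum_{j\notin\Lambda}v_j^2\le\varepsilon .
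\]
\end{theorem}

\begin{theorem}\label{th3}
Let $x<x_c$. The sequence $\xi_n$ is tight, and every limit point $\xi$ has intensity one. For $K\ge1$ and $s>0$, let $A_{K,s}$ be the event that $\int(1+t^2)^{-1}\xi(dt)<K$ and that $\xi$ has exactly two points in $[-2,2]$, both in $(-1,1)$ and at distance less than $s$. Then $\PP(A_{K,s})\le CKs^2$ with an absolute constant $C$. In particular, $\xi$ is not a Poisson process.
\end{theorem}

{\bf Remark 2.} For the Poisson process and large $K$, the probability of $A_{K,s}$ is of order $s$. The exponent $2$ is that of the GOE. We expect $\xi$ to be the GOE sine process, but we do not prove this. We also do not treat $x=x_c$, or other laws with tail index one.

{\bf Remark 3.} The constant arises as follows. We derive a linear recursion for the square roots of the imaginary parts of the diagonal resolvent entries. On a logarithmic scale it becomes an integral operator $T_\ell$ on an interval $[-\ell,\ell]$, where $e^{-2\ell E}$ is the typical imaginary part. This operator is critical exactly at $\ell_*=\pi/(3\sqrt3)$, where it fixes the function $\sin(\sqrt3u+\pi/3)$. The transition occurs when $e^{-2\ell_*E}=1/n$.

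{\bf Remark 4.} Testing the stability of the imaginary part is the idea of Abou-Chacra, Anderson and Thouless \cite{AAT}; rigorous versions on trees are in \cite{AW,ABL}. Determining the typical imaginary part from an oscillating solution of a linearized equation is familiar in physics (see \cite{MF,MG}). Comparing it with the level spacing was proposed in \cite{TBT}. Fractal eigenvectors are known rigorously for the Rosenzweig--Porter model \cite{SW}. Our proofs work with the finite matrix throughout.

Sections 2, 3 and 4 contain the proofs of Theorems \ref{th1}, \ref{th2} and \ref{th3}. All three rest on Proposition \ref{p1}, which is stated in Section 2 and proved in Section 5.

\section{Proof of Theorem 1.1}

Until the last step of this section $x>0$ is arbitrary. Note that $E$ and $\log n$ are of the same order. We write $\lesssim$ for inequalities up to a constant that may depend on $x$ and on fixed test functions. The symbols $O_P$ and $o_P$ refer to bounds in probability.

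Let $H_N$ be the $N\times N$ matrix with the same entry law as $H$, where $|N-n|\le\log^2n$. We write $\av{y_k}=n^{-1}\sum_ky_k$. Unless stated otherwise, $z=E+i\eta$ with $E^2/n\le\eta\le1$, and all estimates are uniform in $N$ and $\eta$. Since the sequence $E_n$ is arbitrary, they also hold with $E$ replaced by $E+O(\Delta)$.

For a resolvent $g=(H_N-z)^{-1}$ define
\[
s_k=(\Im g_{kk})^{1/2}=\sqrt\eta\,\|ge_k\|_2,\qquad
u_k=\frac1{2E}\arsinh\frac{-\Re g_{kk}}{\Im g_{kk}},
\]
\[
c=\av{s_k},\qquad \ell=E^{-1}\log(1/c),\qquad a=\av{|g_{kk}|^{1/2}}.
\]
Add a row and a column with index $0$, with entries $h_{00}$ and $h\in\RR^N$. Let $G$ be the resolvent of the enlarged matrix, and let $\PP_0,\EE_0$ refer to the new row only. Put
\[
b=gh,\qquad \varrho=\sqrt\eta\,\|b\|_2,\qquad w=X+iY=z-h_{00}+h\cdot gh,\qquad u(w)=\frac{\arsinh(X/Y)}{2E}.
\]
Then $Y=\eta+\varrho^2$. With $g$ extended by zero, the Schur formula reads
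\begin{equation}\label{schur}
G_{00}=-1/w,\qquad G=g+G_{00}(e_0-b)(e_0-b)^T.
\end{equation}
The new index has $s_0=\sqrt Y/|w|$ and $u_0=u(w)$. We shall often use the bounds
\begin{equation}\label{basic}
\sum_{k=0}^N|G_{kk}-g_{kk}|\le\frac1\eta,\qquad
\av{|b_k|}\lesssim\frac{\varrho}{\sqrt{n\eta}}\le\frac\varrho E,\qquad
\frac{\varrho}{|w|}\le s_0\le\frac{\varrho}{|w|}+\sqrt\eta\,|G_{00}|.
\end{equation}

The entry law has L\'evy measure $dt/(2nt^2)$. Hence $h=\sum te_k$, summed symmetrically over the points $(k,t)$ of a Poisson process $\Pi$ with this intensity for each $k$. Given a seminorm $\NN$ on $\RR^N$, let $\bar\NN=\av{\NN(e_k)}$, and call $|t|\NN(e_k)$ the size of the point $(k,t)$. The number of points of size above $y$ is Poisson with mean $\bar\NN/y$. In particular, $\varrho$ is a seminorm of $h$ with $\bar\varrho=c$. For weights $\alpha_k\ge0$, the sum $\sum_\Pi t^2\alpha_k$ has the law of $\av{\alpha_k^{1/2}}^2S$, where $S$ is a positive stable variable with $\PP(S>y)\sim y^{-1/2}$.

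\begin{lemma}\label{l1}
a) For every seminorm, $\PP_0(\NN(h)\ge\bar\NN)\ge0.3$.

b) $\PP_0(\varrho>y)\le2c/y$.

c) The difference $D=h\cdot gh-\sum_\Pi t^2g_{kk}$ satisfies $\PP_0(|D|>y)\lesssim\bigl(\av{\Im g_{kk}}/(n\eta y^2)\bigr)^{1/3}$.

d) Let $f$ be bounded and locally Lipschitz, with bounded radial derivative $\dot f(h)=\partial_rf(rh)|_{r=1}$. Then
\begin{equation}\label{dil}
\EE\dot f(h)=\av{\int_0^\infty\EE\bigl[f(h+te_k)+f(h-te_k)-2f(h)\bigr]\frac{dt}{2t^2}}.
\end{equation}
The range $t\le t_0$ contributes $O(n^2t_0\|f\|_\infty)$ to the right side.
\end{lemma}

{\bf Proof.} With probability $1-1/e$ some point has size at least $\bar\NN$. For at least one of the two signs of the largest point, $\NN(h)$ is at least its size. This gives a). The points of size at most $y$ contribute $cy$ to the mean of $\varrho^2$, which gives b).

With probability $1-O(1/L)$ all points have $|t|\le L$. If only such points are kept, the second moment of $D$ is $2(L/n)^2\sum_{j,k}|g_{jk}|^2=2L^2\av{\Im g_{kk}}/(n\eta)$. Optimizing in $L$ gives c).

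Let $p_r$ be the density of $rh_1$ and $p=p_1$. By Fourier transform,
\[
\partial_rp_r|_{r=1}=\int_0^\infty\bigl(p(\cdot+t)+p(\cdot-t)-2p\bigr)\frac{dt}{2nt^2}.
\]
The second difference has $L^1$ norm $\lesssim\min(1,n^2t^2)$. Differentiating $\EE f(rh)$ proves d). \hfill$\square$

\medskip
The identity (\ref{dil}) gives a Wegner estimate down to the level spacing.

\begin{lemma}\label{l2}
We have $\EE|G_{00}|\lesssim E^{-1}$, $\ \EE\Im G_{00}\lesssim E^{-2}$, $\ h\cdot gh=o_P(1)$ and $\EE|EG_{00}+1|^{1/2}\to0$.
\end{lemma}

{\bf Proof.} For the moment allow $E^2/n\le\eta\le E$. Fix $|h_{00}|\le1$ and apply (\ref{dil}) to $f=\arg w$. Here $\dot f=2\Im((z-h_{00})G_{00})$. Replacing $h$ by $h+te_k$ multiplies $w$ by
\[
1+\frac{2tb_k+t^2g_{kk}}{w}=(1+t\mu_1)(1+t\mu_2),\qquad |\mu_1|+|\mu_2|\le2\Bigl|\frac{g_{kk}}w\Bigr|^{1/2}+4\Bigl|\frac{b_k}w\Bigr|.
\]
Each $\mu_i$ is zero or nonreal, because $w$ never vanishes. So the second difference of $f$ is $\sum_i\arg(1-t^2\mu_i^2)$. For $\Re q>0$ one has $\int_0^\infty\log(1+t^2q^2)t^{-2}dt=\pi q$, whence $\int_0^\infty|\arg(1-t^2\mu_i^2)|t^{-2}dt\le\pi|\mu_i|$. Also $\av{|b_k|}/|w|\lesssim s_0/E$ by (\ref{basic}). The values $|h_{00}|>1$ contribute $O(1/n)$ to $\EE_0\Im G_{00}$, since $\int\Im G_{00}\,dh_{00}=\pi$. Altogether,
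\begin{equation}\label{weg}
(E-1)\EE_0\Im G_{00}\le\frac\pi2a\,\EE_0|G_{00}|^{1/2}+\eta\,\EE_0|G_{00}|+\frac CE(\EE_0\Im G_{00})^{1/2}+\frac{CE}n .
\end{equation}

Let $I(\eta)=\EE\Im G_{00}$ and $m(\eta)=\EE|G_{00}|$. By (\ref{basic}), $\EE a^2\lesssim m(\eta)+E^{-2}$. Thus (\ref{weg}) gives
\[
I(\eta)\lesssim(1+\eta)m(\eta)/E+E^{-3}.
\]
On the other hand $|\partial_\eta G_{00}|\le\Im G_{00}/\eta$, so $m(\eta)\le1/E+\int_\eta^EI(y)\,dy/y$. Since $\int_\eta^E(1+y)(Ey)^{-1}dy\lesssim1$, Gronwall's inequality yields $m(\eta)\lesssim1/E$. Hence $I(\eta)\lesssim E^{-2}$ for $\eta\le1$.

It follows that $\sum_\Pi t^2|g_{kk}|$, which has the law of $a^2S$, is $o_P(1)$. So is $D$, by Lemma \ref{l1}c). Thus $h\cdot gh=o_P(1)$ and $EG_{00}\to-1$ in probability. The last claim follows because $EG_{00}$ is bounded in $L^1$. \hfill$\square$

\medskip
We write $g\in\GG_m$ if there are complex numbers $\gamma_k$ with
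\[
\av{|E\gamma_k+1|^{1/2}+E|\Im\gamma_k|}\le\varepsilon_n,\qquad\sum_k|g_{kk}-\gamma_k|\le m/\eta .
\]
By Lemma \ref{l2} we can fix $\varepsilon_n\to0$ so that $\PP(\GG_0)\to1$. By (\ref{basic}), $G\in\GG_m$ implies $g\in\GG_{m+1}$. We call $g$ {\it regular} if
\[
\av{|Eg_{kk}+1|^{1/2}+E\Im g_{kk}}\le\varepsilon_n+E^{-1/5}.
\]
For large $n$ every $g\in\GG_1$ is regular. So is every $g\in\GG_m$ if $m=O(\log n)$ and $\eta\ge E^{5/2}/n$. For a regular $g$, all but $o(n)$ indices have $g_{kk}=-(1+o(1))/E$. As $s_k\ge\sqrt\eta|g_{kk}|$, we get
\begin{equation}\label{reg}
a=(1+o(1))E^{-1/2},\qquad \sqrt\eta/(2E)\le c\le E^{-1/2},\qquad 0<\ell\lesssim1 .
\end{equation}

Let $P_\omega(t)=\Im(t-\omega)^{-1}$, so that $\xi_n(P_\omega)=\Delta\Im\Tr(H-E-\Delta\omega)^{-1}$. We identify $\xi_n$ with the finite measure $\xi_n(dt)/(1+t^2)$ on $\RR\cup\{\infty\}$ and use the weak topology. Such a measure is determined by the numbers $\xi_n(P_\omega)$ with $\Im\omega\ge1$.

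\begin{lemma}\label{l3}
a) Let $g$ be regular and fix $|h_{00}|\le1$. Then $\PP_0(|X-E|>vE)\lesssim1/(E\sqrt v)$ for $v\ge2/E$. Outside any neighbourhood of $1$, the measure $E\,\PP_0(X/E\in\cdot)$ converges weakly to
\[
\mu(dv)=\tfrac12(1-v)^{-3/2}\ind_{v<1}\,dv .
\]

b) The sequence $\xi_n$ is tight, and every limit point satisfies $\EE\xi(P_\omega)\le\pi$ for $\Im\omega\ge1$.
\end{lemma}

{\bf Proof.} We have $X=E-h_{00}+a_+^2S_+-a_-^2S_-+\Re D$, where $S_\pm$ are independent copies of $S$ and $a_\pm=\av{(\Re g_{kk})_\pm^{1/2}}$. By regularity $Ea_-^2\to1$, $Ea_+^2\to0$ and $\PP_0(|D|>y)\lesssim E^{-1}y^{-2/3}$. This proves a).

Tightness follows from Lemma \ref{l2}. That lemma also gives $\EE|G_{00}|^{1/2}=(1+o(1))E^{-1/2}$. So at $z=E+\Delta\omega$, by (\ref{weg}) and (\ref{reg}),
\[
\EE[\xi_n(P_\omega);\GG_0]\le n\Delta\,\EE[\Im G_{00};\,g\text{ regular}]\le\pi+o(1).
\]
Fatou's lemma gives b). \hfill$\square$

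\medskip
We come to the basic recursion. For a function $\Psi$ on $\RR$ put $J(\beta)=\int_{-\beta}^\beta\Psi$ and
\[
T_\ell\Psi(u)=\int_\beta^\ell\bigl(\Psi(\gamma)+J(\gamma)\bigr)d\gamma+\ind_{u>0}J(\beta),\qquad\text{where }\beta=\min(|u|,\ell).
\]

\begin{proposition}\label{p1}
Let $\Psi$ be bounded and Lipschitz. Uniformly over regular $g$,
\begin{equation}\label{rec}
\EE_0\frac{\varrho\,\Psi(u(w))}{|w|}=\av{s_kT_\ell\Psi(u_k)}+o(c).
\end{equation}
Moreover, uniformly over seminorms with $\bar\NN\le c/E^2$,
\begin{equation}\label{rec2}
\EE_0\frac{\min(\varrho,\NN(h))}{|w|}=o(c).
\end{equation}
\end{proposition}

The operator $T_\ell$ can be analysed explicitly. Let
\[
\ell_*=\frac{\pi}{3\sqrt3}=\frac1{2x_c},\qquad\Psi_*(u)=\sin(\sqrt3u+\pi/3).
\]
For $\Psi_*$ we have $J(\beta)=\sin\sqrt3\beta$, and
\[
\int_\beta^{\ell_*}(\Psi_*+J)=\Psi_*(-\beta),\qquad\Psi_*(-\beta)+J(\beta)=\Psi_*(\beta).
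\]
For $0<\ell_0\le\ell_*$, let $\Psi_{\ell_0}$ equal $\Psi_*$ on $[-\ell_0,\ell_0]$ and be continued by constants on both sides. The two identities give
\begin{equation}\label{eig}
T_{\ell_0}\Psi_{\ell_0}=\Psi_{\ell_0}-\Psi_*(-\ell_0),\qquad \Psi_*(-\ell_0)\le\Psi_{\ell_0}\le1 .
\end{equation}
The number $\Psi_*(-\ell_0)$ is positive for $\ell_0<\ell_*$ and zero for $\ell_0=\ell_*$. For $\Psi\ge0$, the function $T_\ell\Psi$ increases with $\ell$.

\begin{proposition}\label{p2}
Let $0<\ell_0<\ell_*$, $N=n+O(1)$ and $E^{5/2}/n\le\eta\le1$. Then $c=O_P(e^{-\ell_0E}+\sqrt\eta/E)$.
\end{proposition}

{\bf Proof.} Take $\Psi=\Psi_{\ell_0}$ and $d=\Psi_*(-\ell_0)>0$. Let $g$ be regular. If $\ell\le\ell_0$, then by (\ref{eig}) the right side of (\ref{rec}) is at most $(1-d/2)\av{s_k\Psi(u_k)}$. If $\ell>\ell_0$, it is $O(c)=O(e^{-\ell_0E})$.

Let $A_m=\EE[\av{s_k\Psi(u_k)};\GG_m]$, computed for $H_{N-m}$. We use the symmetry of the indices, the last inequality in (\ref{basic}) and Lemma \ref{l2}. For $m=O(\log n)$ they give
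\[
A_m\le(1-d/3)A_{m+1}+C\bigl(e^{-\ell_0E}+\sqrt\eta/E\bigr).
\]
Also $A_m\lesssim1$ by Lemma \ref{l2}. Iterating $\lceil3d^{-1}\log n\rceil$ times gives $A_0\lesssim e^{-\ell_0E}+\sqrt\eta/E$. It remains to recall that $\Psi\ge d$ and $\PP(\GG_0)\to1$. \hfill$\square$

\medskip
Apply Proposition \ref{p2} and Lemma \ref{l1}b) at $\eta=E^{5/2}/n$. For real $\lambda$ we have $|\lambda-E-i\eta|\lesssim\sqrt E\,|\lambda-E-\Delta\omega|$. Hence, uniformly for $\omega$ in a compact subset of the upper half-plane,
\begin{equation}\label{micro}
\|g(E+\Delta\omega)h\|_2=O_P\bigl(\sqrt n\,e^{-\ell_0E}+E^{-1/2}\bigr).
\end{equation}

Next, delete the rows and columns $1$ and $2$ of $H$. Let $g$ be the resolvent of the remaining matrix and $\xi_n'$ its rescaled point process. Let $h^1,h^2\in\RR^{n-2}$ be the deleted rows, and set
\[
\Sigma(z)=(h^i\cdot g(z)h^j)_{i,j=1,2},\qquad B(z)={\rm diag}(h_{11},h_{22})-\Sigma(z),\qquad \sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
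\]
These objects do not depend on $h_{12}$. The upper left $2\times2$ block $\Gamma$ of $G=(H-z)^{-1}$ satisfies
\begin{equation}\label{pair}
\Gamma=(h_{12}\sigma_1+B-z)^{-1},\qquad\Tr G-\Tr g=\Tr\Gamma(1+\partial_z\Sigma).
\end{equation}
Both $\|\partial_z\Sigma\|$ and $\|\Im\Sigma\|/\Im z$ are at most $\|gh^1\|_2^2+\|gh^2\|_2^2$. Also $B(E+\Delta\omega)=o_P(1)$ for fixed $\omega$ with $\Im\omega\ge1$. This follows from Lemma \ref{l2} by polarization, because $h^1+h^2$ has the law of $2h^1$.

Now suppose that $x>x_c$. Choose $\ell_0<\ell_*$ with $\ell_0x>1/2$, so that (\ref{micro}) is $o_P(1)$. Put $B_0=\Re B(E+i\Delta)$. On an event independent of $h_{12}$ whose probability tends to one, we have $B_0=o(1)$ and, locally uniformly in $\omega$,
\[
B(E+\Delta\omega)=B_0+o(\Delta),\qquad\partial_z\Sigma(E+\Delta\omega)=o(1).
\]
Since $h_{12}=o_P(1)$, formula (\ref{pair}) shows that $\xi_n(P_\omega)-\xi_n'(P_\omega)=o_P(1)$. Pass to a subsequence along which $\xi_n$, and hence $\xi_n'$, converges to $\xi$.

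Let $t$ range over a bounded interval. The larger eigenvalue of $h_{12}\sigma_1+B_0$ equals $E+\Delta t$ for two values $h_{12}=\pm E(1+o(1))$, and $|dh_{12}/dt|=\Delta(1+o(1))$. Its unit eigenvector is $v=(1,\pm1)/\sqrt2+o(1)$. For these values of $h_{12}$, (\ref{pair}) gives
\[
\Delta\,\Gamma(E+\Delta\omega)=\frac{vv^T}{t-\omega}+o(1),\qquad\xi_n(P_\omega)=\xi_n'(P_\omega)+P_\omega(t)+o(1).
\]
Suppose that $\xi_n'(P_i)$ stays bounded and that $\xi_n'$ has no point within a fixed distance $\varepsilon'$ of $t$. By the second relation, $\xi_n$ has exactly one point within $\varepsilon'/2$ of $t$, and this point is $t+o(1)$. By the first, the rescaled spectral measure of $v$ tends to $\delta_t$. So the corresponding eigenvector of $H$ is $\pm v+o(1)$. The excluded values of $t$ have expected measure $O(\varepsilon')$ by Lemma \ref{l2}.

Let $\varepsilon<1/10$, and let $\xi_n^\varepsilon$ be the part of $\xi_n$ whose eigenvectors have the form stated in the theorem. Such an eigenvector determines its pair $\{i,j\}$. Summed over all pairs and both signs, the weight of $dt$ is
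\begin{equation}\label{count}
\binom n2\cdot2\cdot\frac{1+o(1)}{2nE^2}\cdot\Delta\,dt=(1+o(1))\,dt .
\end{equation}
Let $f$ be a finite positive combination of the $P_\omega$ with $\Im\omega\ge1$. Let $F\ge0$ be continuous with compact support. Letting $\varepsilon'\to0$ and enlarging the range of $t$, we obtain
\begin{equation}\label{palm}
\EE\,\xi(f)F(\xi(f))\ge\liminf_n\EE\,\xi_n^\varepsilon(f)F(\xi_n(f))\ge\int f(t)\,\EE F(\xi(f)+f(t))\,dt .
\end{equation}
The inequality between the outer terms extends to bounded continuous $F\ge0$ by monotone convergence. For $F=1$ the reverse inequality is Lemma \ref{l3}b). Applying it to $F$ and to $\|F\|_\infty-F$, we see that the outer terms are always equal.

The choice $F(y)=e^{-sy}$ shows that $L(s)=\EE e^{-s\xi(f)}$ solves $L'=-L\int fe^{-sf}$. Thus $L(1)=\exp(-\int(1-e^{-f}))$, and $\xi$ is the Poisson process. Equality in (\ref{palm}) also gives $(\xi_n-\xi_n^\varepsilon)(P_i)=o_P(1)$. So with probability tending to one, $\xi_n=\xi_n^\varepsilon$ on $[-R,R]$. This completes the proof of Theorem \ref{th1}.

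\section{Proof of Theorem 1.2}

Let $x<x_c$. Fix $0<\delta<(1-\theta)/5$ and put $\eta=n^{-1+\delta}$. All sizes in this section are $N=n+O(1)$. The main task is to match Proposition \ref{p2} by a lower bound on $c$. For this we need to know that one row rarely changes $c$. By (\ref{schur}), $Ge_j=ge_j-b_jGe_0$ for $j\neq0$. Hence, with $\mathfrak b=(1+\|gh\|_1)/n$,
\begin{equation}\label{dc}
|c(G)-c(g)|\le s_0\mathfrak b,\qquad\|Ge_0\|_1=n\mathfrak b/|w| .
\end{equation}

\begin{lemma}\label{l4}
Let $g$ be regular, $c\le E^{-2}$ and $y=E^3c^2$. For every seminorm $\NN$,
\[
\PP_0\bigl(|w|\le2y,\ \NN(h)\ge\bar\NN\bigr)\gtrsim y/E^2 .
\]
\end{lemma}

{\bf Proof.} By Lemmas \ref{l1} and \ref{l3}, with probability at least $1/4$ the process $\Pi$ has no point with $|t|\ge E/2$, and $|X-E|\le E/10$, $\varrho\le Ec$, $\NN(h)\ge\bar\NN$. On this event, by (\ref{basic}), at least $n/2$ indices satisfy $|Eg_{kk}+1|\le1/10$, $s_k\le10c$ and $|b_k|\le1/100$.

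Add a point $(k,t)$ with such a $k$ and $E/2\le|t|\le2E$. The new imaginary part is at most $\eta+(21Ec)^2\le y$. The new real part $X+2t\Re b_k+t^2\Re g_{kk}$ has slope at most $5$ in modulus, and changes sign on both intervals $\pm[E/2,2E]$. So on each interval $|w|\le2y$ for a set of $t$ of measure at least $y/5$. By convexity, $\NN(h+te_k)\ge\NN(h)$ on the whole of one of the two intervals. The added point is the only one with $|t|\ge E/2$, and its intensity is at least $1/(8nE^2)$. Mecke's formula \cite[Theorem 4.1]{LP} gives the claim. \hfill$\square$

\begin{lemma}\label{l5}
Let $\kappa=n^{-2}\sum_{j,k}|g_{jk}|$. With probability tending to one, $\kappa\le n^{-\delta/3}c^2$.
\end{lemma}

{\bf Proof.} Minkowski's inequality gives $\sum_k\|Ge_k\|_1^2\le(\sum_j\|Ge_j\|_2)^2$. By symmetry, the ratio $r=\|Ge_0\|_1/\sum_j\|Ge_j\|_2$ has $\EE r^2\le1/(N+1)$.

By Proposition \ref{p2}, the event that $g$ is regular and $c\le E^{-2}$ has probability tending to one. On it, apply Lemma \ref{l4} to $\NN(h)=\|gh\|_1/n$, for which $\bar\NN=\kappa$. When $|w|\le2y$ and $\NN(h)\ge\kappa$, (\ref{dc}) gives
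\[
r\ge\frac{\sqrt\eta\,\mathfrak b}{|w|c+\sqrt Y\mathfrak b}\gtrsim\sqrt{\frac\eta y}\,\min\Bigl(1,\frac\kappa{c\sqrt y}\Bigr).
\]
So the expectation of $\min(1,\kappa^2/(E^3c^4))$ over our event is $O(E^2n^{-\delta})$. Markov's inequality finishes the proof. \hfill$\square$

\begin{proposition}\label{p3}
For every $\ell_1>\ell_*$, $\ \PP(c\le e^{-\ell_1E})\to0$.
\end{proposition}

{\bf Proof.} Let $\mathcal H$ be the event that the resolvent belongs to $\GG_0$ and satisfies the bound of Lemma \ref{l5}. Its probability tends to one. For the matrix of size $N$ write $c_N=c$, and define a probability measure by $\nu_N(\Psi)=c^{-1}\av{s_k\Psi(u_k)}$. Let $r=Ce^{-\ell_1E}$ with an arbitrary fixed $C$.

Take $\Psi=\Psi_{\ell_*}$. It vanishes for $u\le-\ell_*$ and is at least $\sqrt3/2$ for $u\ge0$. By (\ref{eig}) and the definition of $T_\ell$, for $\ell\ge\ell_*$ we have
\begin{equation}\label{sub}
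T_\ell\Psi\ge\bigl(1+\tfrac{\sqrt3}2(\ell-\ell_*)\bigr)\Psi,\qquad T_\ell\Psi\ge\tfrac{\sqrt3}4\,T_\ell1 .
\end{equation}

{\it Step 1.} Let $g\in\mathcal H$ and fix $\varepsilon\in(0,1)$. Suppose $c(G)>(1+\varepsilon)c$, where $c=c(g)$. By (\ref{dc}) and $s_0\le Y^{-1/2}$, we get $\mathfrak b>\varepsilon c\sqrt Y$. Since $1/n=o(c\sqrt\eta)$ by (\ref{reg}), it follows that
\[
\varrho\le\NN(h):=\frac{2\|gh\|_1}{\varepsilon cn}.
\]
Here $\bar\NN=2\kappa/(\varepsilon c)\le c/E^2$. By (\ref{rec2}), formula (\ref{rec}) remains true when the expectation is restricted to $c(G)\le(1+\varepsilon)c$. By symmetry,
\[
\EE[\nu_{N+1}(\Psi);c_{N+1}\le2r]=\frac{N+1}n\,\EE\Bigl[\frac{s_0\Psi(u_0)}{c(G)};\,c(G)\le2r\Bigr].
\]
As $\varepsilon$ is arbitrary, we conclude that
\begin{equation}\label{grow}
\EE[\nu_{N+1}(\Psi);c_{N+1}\le2r]\ge\EE[\nu_N(T_\ell\Psi);c_N\le r,\mathcal H]-o(1).
\end{equation}
By (\ref{sub}), the right side is at least $\lambda\,\EE[\nu_N(\Psi);c_N\le r]-o(1)$, where $\lambda>1$ depends only on $\ell_1$. We may iterate any fixed number of times, and $\nu(\Psi)\le1$. Therefore $\EE[\nu_N(\Psi);c_N\le r]\to0$ for all $C$ and all $N=n+O(1)$. Returning to (\ref{grow}) and (\ref{sub}), we also get
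\begin{equation}\label{T1}
\EE[\nu_N(T_\ell1);\,c_N\le r,\ g\text{ regular}]\to0 .
\end{equation}

{\it Step 2.} For a regular resolvent most indices have $u_k>0$ and $s_k\gtrsim\sqrt\eta/E$. Thus $\nu(\Psi)\gtrsim\sqrt\eta/(Ec)$. By Step 1, $\sqrt\eta/(Ec)$ tends to zero in probability on $\{c\le r\}$. Moreover $\av{|G_{kk}|}=O_P(1/E)$ by Lemma \ref{l2}. So $\PP(c(G)\le r)=\PP(\mathcal E)+o(1)$, where
\[
\mathcal E=\bigl\{G\in\mathcal H,\ c(G)\le r,\ \sqrt\eta\av{|G_{kk}|}\le c(G)/4\bigr\}.
\]
This event is symmetric in the indices. Hence the last inequality in (\ref{basic}) gives
\[
\PP(\mathcal E)\le2\,\EE\Bigl[\frac{\varrho}{|w|\,c(G)};\mathcal E\Bigr].
\]
Where $c(g)>2c(G)$, we have $s_0\mathfrak b\ge c(G)$ by (\ref{dc}). There the integrand is at most
\[
\frac{s_0^2\mathfrak b}{c(G)^2}\le\frac{\|Ge_0\|_1}{n\,c(G)^2}.
\]
By symmetry and the definition of $\mathcal H$, this part contributes $O(n^{-\delta/3})$. On the rest of $\mathcal E$, the resolvent $g$ is regular, $c(g)\le2r$, and the integrand is at most $2\varrho/(|w|c(g))$. This part tends to zero by (\ref{rec}) and (\ref{T1}). Thus $\PP(\mathcal E)\to0$. \hfill$\square$

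\medskip
We next pass from the average $c$ to all rows at once.

\begin{lemma}\label{l6}
With probability tending to one, $\max_j\Im(H-E-i\eta)^{-1}_{jj}\le n^{\theta+3\delta}$.
\end{lemma}

{\bf Proof.} Let $N=n-1$, so that $G$ is the resolvent of $H$. Put $y_0=n^{-\theta-\delta}$. Since $2\ell_*x=\theta$, Propositions \ref{p2} and \ref{p3} show that with probability tending to one $g$ is regular and $y_0\le c^2\le E^{-4}$. Let
\[
\phi(v)=\min(v,(2/y_0-v)_+),\qquad W(g)=\av{\phi(\Im g_{kk})}.
\]
By (\ref{basic}), $|W(G)-W(g)|\le n^{-\delta}$. Apply Lemma \ref{l4} with $\NN=\varrho$. On its event $c^2/(4y^2)\le\Im G_{00}\le1/y_0$, so $\EE_0\phi(\Im G_{00})\gtrsim E^{-5}$. By symmetry,
\[
\PP\bigl(W(g)\le3n^{-\delta/2}\bigr)\le CE^5\,\EE\bigl[W(G);W(G)\le4n^{-\delta/2}\bigr]+o(1)\to0 .
\]
Hence with probability tending to one $W(G)\ge2n^{-\delta/2}$. Then all $n$ minors have $W\ge n^{-\delta/2}$.

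Fix a minor with $W(g)\ge n^{-\delta/2}$ and put $r=n^{-\delta}\sqrt{y_0}$. It suffices to show that $\PP_0(\varrho<r)\le n^{-2}$. Indeed $\Im G_{00}\le\varrho^{-2}$, and we can then sum over the $n$ rows.

Let $m=\lfloor\log^2n\rfloor$. Write $h=\sum_{i=1}^mh^{(i)}$, where the $h^{(i)}$ are independent copies of $h/m$, and put $V_i=\sqrt\eta\,gh^{(i)}$. Let $P$ be an orthogonal projection of rank at most $m$, and let $\NN(h)=\sqrt\eta\|(1-P)gh\|_2$. Then
\[
\sum_k\bigl(s_k^2-\NN(e_k)^2\bigr)=\eta\Tr Pgg^*\le m/\eta .
\]
If $s_k^2\le2/y_0$, then $\NN(e_k)\ge\sqrt{y_0/2}\,\NN(e_k)^2$. Consequently
\[
\bar\NN\ge\sqrt{y_0/2}\,\bigl(W(g)-mn^{-\delta}\bigr)\ge mr .
\]
Call $i$ {\it free} if $V_i$ is at distance at least $r$ from the span of $V_1,\dots,V_{i-1}$. By Lemma \ref{l1}a), each $i$ is free with conditional probability at least $0.3$. So there are at least $m/8$ free indices, except with probability exponentially small in $m$.

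Multiply the $V_i$ by independent random signs. This changes neither their joint law nor the set of free indices. Given the other signs, at most one choice of the free signs makes $\|\sum\pm V_i\|_2<r$. Indeed, two such sums would differ by at least $2r$, as one sees from the last index where their signs differ. Thus $\PP_0(\varrho<r)$ is exponentially small in $m$. \hfill$\square$

\medskip
An eigenvector with $|\lambda-E|\le\eta$ satisfies $v_j^2\le2\eta\Im G_{jj}$. By Lemma \ref{l6} this is at most $2n^{\theta-1+4\delta}$. As $\delta$ is arbitrarily small, the first bound of Theorem \ref{th2} follows.

For the second bound we return to (\ref{pair}) at $z=E+\Delta\omega$, with $\omega$ fixed and $\Im\omega\ge1$. We may assume $\varepsilon<\theta$, and we put $\varepsilon_1=\varepsilon/5$. Call $\{i,j\}$ a {\it heavy pair} if $|h_{ij}|\ge E/2$ and all other entries in the rows $i$ and $j$ are smaller than $E/2$ in modulus. Heavy pairs are disjoint. Let $\Lambda$ be the union of the heavy pairs with $\Im(G_{ii}+G_{jj})\ge n^{\theta-4\varepsilon_1}$. By Lemma \ref{l2}, $|\Lambda|\le n^{1-\theta+\varepsilon}$ with probability tending to one.

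As a function of $t=h_{12}$, the determinant of $\Gamma^{-1}$ is $-(t-t_+)(t-t_-)$, where
\[
t_\pm=-B_{12}\pm\sqrt{(z-B_{11})(z-B_{22})}=\pm E(1+o_P(1)).
\]
The roots are not real. By (\ref{micro}) with $\ell_0$ close to $\ell_*$, we have $|\Im t_\pm|\le n^{-\theta+\varepsilon_1}$ with probability tending to one. The logarithmic derivative of the determinant is
\[
2\Gamma_{12}=(t-t_+)^{-1}+(t-t_-)^{-1}.
\]
Also $\Im\Tr\Gamma\ge2|\Im\Gamma_{12}|$, because $\Im\Gamma$ is positive definite. So for $|t-\Re t_\pm|\le n^{\varepsilon_1}|\Im t_\pm|$,
\[
\Im\Tr\Gamma\ge(1-o(1))\frac{|\Im t_\pm|}{|t-t_\pm|^2}\ge n^{\theta-4\varepsilon_1}.
\]
The integral of the middle expression over each of these two intervals is $\pi-o(1)$.

Let $Z_n=\xi_n(P_\omega)$ and $Z_n^\Lambda=\Delta\sum_{j\in\Lambda}\Im G_{jj}\le Z_n$. By (\ref{basic}), $|Z_n-\xi_n'(P_\omega)|\le2$. We integrate over $h_{12}$ and count pairs as in (\ref{count}). For every $K$ this gives
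\[
\liminf_n\EE[Z_n^\Lambda;Z_n\le K+2]\ge\pi\liminf_n\PP(\xi_n'(P_\omega)\le K)\ge\pi-C/K .
\]
By Lemma \ref{l3}b), $\limsup_n\EE[Z_n;Z_n\le K+2]\le\pi$. Letting $K\to\infty$, we find
\begin{equation}\label{mass}
Z_n-Z_n^\Lambda=o_P(1),\qquad\EE\xi(P_\omega)=\pi\ \text{ for every limit point }\xi .
\end{equation}
Take $\omega=i$. Every eigenvector with $|\lambda-E|\le R\Delta$ has $\sum_{j\notin\Lambda}v_j^2\le(1+R^2)(Z_n-Z_n^\Lambda)$. This completes the proof of Theorem \ref{th2}.

\section{Proof of Theorem 1.3}

Tightness was shown in Lemma \ref{l3}. By (\ref{mass}), the mean of any limit point is the Lebesgue measure, with no mass at infinity. To prove repulsion we first give $H$ a Gaussian component. We use the moment comparison method of \cite{TV}. The idea of replacing the small entries of a L\'evy matrix by Gaussian ones comes from \cite{ALY}.

Keep $\delta$ as in Section 3 and put $\tau=n^{-1+\delta/10}$, $\sigma^2=\tau/n$. Each entry of $H$ is the sum of the points of a Poisson process. Call a point small if it is at most $\tau$ in modulus for an off-diagonal entry, or at most $2\tau$ for a diagonal entry. The small points have total variance $\sigma^2$ and $2\sigma^2$, respectively. To form $H(s)$, multiply their intensity by $1-s$ and add independent Gaussians with $s$ times these variances. Then $H(0)=H$, and $H(1)$ is the sum of a matrix $H'$ and an independent GOE matrix.

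\begin{lemma}\label{l7}
The rescaled point processes of $H$ and $H(1)$ have the same limit points.
\end{lemma}

{\bf Proof.} For a symmetric matrix with resolvent $G$, set
\[
d_k=1+\sum_{m\ge0:\ 2^m\Delta\le1}\Im G_{kk}(E+i2^m\Delta),\qquad Q=\sum_kd_k^2,\qquad Q_0=n^{2-\delta/2}.
\]
The function $y\Im G_{kk}(E+iy)$ increases in $y$ and is at most $1$. So for $H$, Lemma \ref{l6} gives $\max_kd_k\lesssim n^{1-\delta}\log n$ with probability tending to one. Lemma \ref{l2} gives $\EE\sum_kd_k\lesssim n$. Hence $Q(H)=o_P(Q_0)$.

Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $F$ be the product of $\chi(Q/Q_0)$ and a bounded smooth function, with bounded derivatives, of finitely many variables $\xi_n(P_\omega)$. At all the spectral parameters involved, the spectral theorem and the Cauchy--Schwarz inequality give
\[
|G_{kl}|+\Delta|(G^2)_{kl}|\lesssim\sqrt{d_kd_l}.
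\]
Let $\partial$ be the derivative in $h_{ij}$. The resolvent expansion shows that for $1\le p\le4$,
\[
|\partial^pd_k|\lesssim d_k(d_id_j)^{p/2}\log n,\qquad|\partial^p\xi_n(P_\omega)|\lesssim(d_id_j)^{p/2}.
\]
Therefore $|\partial^4F|\lesssim\ind_{Q\le2Q_0}(d_id_j)^2\log^4n$. Moreover $\tau\sqrt{Q_0}\log n\to0$. So if one entry of a matrix with $Q\le2Q_0$ changes by at most $2\tau$, all $d_k$ change by a factor $1+o(1)$.

The generators of the small points and of the Gaussian part agree up to third order. Taylor's formula now gives
\[
\Bigl|\frac d{ds}\EE F(H(s))\Bigr|\lesssim\frac{\tau^3\log^4n}n\,\EE\Bigl[\sum_{i,j}d_i^2d_j^2;\,Q\le3Q_0\Bigr]\lesssim\frac{\tau^3Q_0^2\log^4n}{n}=n^{-7\delta/10}\log^4n .
\]
The case $F=\chi(Q/Q_0)$ shows that the cutoff tends to one in probability for $H(1)$ as well. It can therefore be removed at both ends. \hfill$\square$

\medskip
Given $H'$, the ordered eigenvalues of $H(1)$ have a density proportional to
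\[
\prod_{i<j}|\lambda_i-\lambda_j|\;e^{-\sum\lambda_i^2/4\sigma^2}\,I(\lambda),\qquad
I(\lambda)=\int_{O(n)}\exp\frac{\Tr\bigl(O\,{\rm diag}(\lambda)\,O^TH'\bigr)}{2\sigma^2}\,dO .
\]
The function $I$ is convex and symmetric. If two coordinates are moved apart with their sum fixed, it therefore does not decrease.

Let $t_1<\dots<t_n$ be the rescaled eigenvalues. For a given $k$, condition on $m=(t_k+t_{k+1})/2$ and on all the other $t_j$. Suppose that
\[
t_{k-1}<-2,\qquad t_{k+2}>2,\qquad|m|<1,\qquad\sum_{j\ne k,k+1}(1+t_j^2)^{-1}<K,
\]
where $t_0=-\infty$ and $t_{n+1}=\infty$. Then $\sum_{j\ne k,k+1}(t_j-m)^{-2}\le5K$. On $[0,2]$, the gap $v=t_{k+1}-t_k$ has a conditional density proportional to
\[
v\,I(v)\,e^{-\Delta^2v^2/8\sigma^2}\prod_{j\ne k,k+1}\Bigl(1-\frac{v^2}{4(t_j-m)^2}\Bigr),
\]
with $I(v)$ nondecreasing. Since $\Delta=o(\sigma)$, the last two factors together lie in $[1/2,1]$ for $v\le(5K)^{-1/2}$. So the conditional probability that $v<s$ is at most $10Ks^2$.

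In any configuration our conditions hold for at most three values of $k$. Hence the event $A_{K,s}$ has probability at most $30Ks^2$ for $H(1)$. It is open in the space of configurations, so by Lemma \ref{l7} the bound passes to $\xi$. This completes the proof of Theorem \ref{th3}.

\section{Proof of Proposition 1}

Fix a regular $g$. The values $|h_{00}|>1$ contribute at most $n^{-1}\eta^{-1/2}=o(c)$ to (\ref{rec}) and (\ref{rec2}). We therefore fix $|h_{00}|\le1$, and $\EE$ now denotes the expectation in $h$. Let $\chi$ be the cutoff from Section 4, and put
\[
M=E^{1/10},\quad t_0=n^{-10},\quad r_k=\frac{\Re g_{kk}}{Es_k^2},\quad\beta_k=\min(|u_k|,\ell),\quad\gamma(y)=\min\Bigl(\frac{\log_+(1/y)}E,\ell\Bigr).
\]
We write $A(\psi)=\av{s_k\int_{\beta_k}^\ell\psi}$. The value of $X$ at $h+te_k$ is denoted by
\[
X_{k,t}=X+2t\Re b_k+t^2\Re g_{kk}.
\]

We first compute expectations that have no singularity at $X=0$. They are governed by the largest point of $\Pi$.

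\begin{lemma}\label{l8}
Let $\psi$ and $\varphi$ be Lipschitz, with $|\varphi(v)|\lesssim1/(1+|v|)$. Let $\Phi(y)=y\chi(y/M)\psi(\gamma(y))$.

a) $\EE\,\Phi(\varrho)\varphi(X/E)=E\varphi(1)A(\psi)+o(Ec)$.

b) If $\varphi$ vanishes near $1$, then
\[
\EE\,\Phi(\varrho)\varphi(X/E)=A(\psi)\int\varphi\,d\mu+\av{s_k\int_0^\infty\Phi(y)\varphi(1+r_ky^2)\frac{dy}{y^2}}+o(c)=O(c).
\]

c) For fixed $0<\delta<1/10$, with $C$ independent of $\delta$,
\[
\av{\int_{|t|\ge t_0}\min(|t|s_k,M)\,\PP(|X_{k,t}|\le\delta E)\frac{dt}{t^2}}\le C\delta c+o(c).
\]
The same statements hold with $2M$ in place of $M$.
\end{lemma}

{\bf Proof.} Let $y_*$ be the largest size $|t|s_k$ of a point of $\Pi$, so that $\PP(y_*<y)=e^{-c/y}$. Let $\varrho'$ be the value of $\varrho$ after this point is removed. Then $|\varrho-y_*|\le\varrho'$ and $\EE(\varrho'^2\mid y_*)=cy_*$. Hence $\|\varrho-y_*\|_{L^{3/2}}\lesssim c$. Since $\Phi$ has a bounded Lipschitz constant, replacing $\varrho$ by $y_*$ costs $O(c)$. In case b) it costs only $O(cE^{-1/3})$, by H\"older's inequality and Lemma \ref{l3}a).

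By Mecke's formula, with $t=\pm y/s_k$ and the sign averaged,
\[
\EE\,\Phi(y_*)\varphi(X/E)=\av{s_k\int_0^\infty\chi(y/M)\psi(\gamma(y))\,\EE[\varphi(X_{k,t}/E);y_*<y]\,\frac{dy}y}.
\]
The range $y\le c/E$ contributes $O(ce^{-E})$. What remains, $c/E\le y\le2M$, has logarithmic length $O(E)$.

The variable $\Re b_k$ is Cauchy with scale $\lesssim\|ge_k\|_1/n\lesssim s_k/\sqrt{n\eta}\le s_k/E$. Thus
\begin{equation}\label{cross}
X_{k,t}/E-(X/E+r_ky^2)\ \text{ is Cauchy with scale }\lesssim y/E^2 .
\end{equation}
Dropping this difference costs $O(c\cdot E\cdot ME^{-2}\log E)=o(c)$. So we may replace the inner expectation by
\[
Z_k(y)=\EE[\varphi(X/E+r_ky^2);y_*<y].
\]

Put $\tau=|r_k|^{1/2}y$. Call $\{E^2c\le y\le1,\ \tau\le1/E\}$ the main range. Since $\log_+(E|r_k|^{1/2})=E|u_k|+O(\log E)$, the integral of $\psi(\gamma(y))\,dy/y$ over it is
\[
E\int_{\beta_k}^\ell\psi+O(\log E).
\]
The rest of the set $\{c/E\le y\le2M,\ \tau\le E\}$ has logarithmic length $O(\log E)$. Uniformly, $Z_k=\varphi(1)+o(1)$ in the main range and $Z_k=o(1)$ for $\tau\ge E$. This proves a).

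In case b), choose $\varepsilon>0$ so that $\varphi=0$ on $[1-2\varepsilon^2,1+2\varepsilon^2]$. By Lemma \ref{l3}a), $Z_k=O(1/E)$ for $\tau\le\varepsilon$. In the main range $\PP(y_*\ge y)\le E^{-2}$, so there $EZ_k=\int\varphi\,d\mu+o(1)$. Hence $\tau\le\varepsilon$ contributes $A(\psi)\int\varphi\,d\mu+o(c)$.

For $\tau>\varepsilon$ we remove the condition $y_*<y$. As $\PP(y_*\ge y)\le c/y$, the cost is
\[
\lesssim c\av{s_k|r_k|^{1/2}}\le ca/\sqrt E=o(c).
\]
Then we replace $X/E$ by $1$. The cost is at most a constant times
\[
c\,\max_\pm\int_\varepsilon^\infty\EE\bigl|\varphi(X/E\pm\tau^2)-\varphi(1\pm\tau^2)\bigr|\frac{d\tau}\tau .
\]
By Lemma \ref{l3}a) the expectation tends to zero and is $O(1/\tau)$, so this is $o(c)$. Since $\varphi(1\pm\tau^2)=0$ for $\tau\le\varepsilon$, we have proved b).

For c) we use the elementary bound
\begin{equation}\label{elem}
\int_{t_0}^\infty\min(tv,M)\frac{dt}{t^2}\lesssim E(v+n^{-2}),\qquad v\ge0 .
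\end{equation}
It shows that the indices with $s_k\le n^{-2}$ contribute $o(c)$. For the other indices put $y=|t|s_k$. The range $y\ge\sqrt E$ contributes $O(cM/\sqrt E)$. The remaining range has logarithmic length $O(E)$. In it, by (\ref{cross}),
\[
\PP(|X_{k,t}|\le\delta E)\le\PP(|X/E+r_ky^2|\le2\delta)+o(1/E).
\]
The probability on the right is $O(\delta/E)$ for $\tau^2\le\delta$ and $O(1/E)$ for $\delta\le\tau^2\le1/4$. For any value of $X$, the set of $y$ with $\tau^2\ge1/4$ and $|X/E+r_ky^2|\le2\delta$ has logarithmic length $O(\delta)$. Adding these contributions gives c). \hfill$\square$

\medskip
We now prove the proposition. Fix a small $\delta>0$. Constants in $O(\cdot)$ and $\lesssim$ will not depend on $\delta$, while the terms $o(c)$ may. Write $\chi$ for $\chi(\varrho/M)$, and let $Q=\EE[\varrho/|w|]$, which is finite. By Lemma \ref{l1}b) and Lemma \ref{l8}b),
\begin{equation}\label{crude}
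\EE\varrho\chi\lesssim Ec,\qquad\EE\frac{\varrho(1-\chi)}{|w|}\lesssim\frac c{M^2},\qquad\EE[\varrho;\,\varrho\le2M,\ |X|\le2\delta E]\lesssim\delta c+o(c).
\end{equation}
By (\ref{reg}), $\varrho^2\le Y\lesssim E^2\varrho^2$ when $\varrho\ge c$. Therefore
\begin{equation}\label{ug}
u(X'+iY)=\gamma(\varrho)+o(1)\qquad\text{if }c\le\varrho\le2M\text{ and }\delta E\le X'\le2E .
\end{equation}

{\it The region $|X|>\delta E$.} The part $\varrho<c$ contributes $o(c)$. So does the part $X/E\notin[1/2,2]$, by Lemma \ref{l8}b). In the remaining part $|w|=X(1+o(1))$. We use (\ref{ug}) and Lemma \ref{l8}a), with $\varphi(v)=1/v$ on $[1/2,2]$, and get
\begin{equation}\label{outer}
\EE\Bigl[\frac{\varrho\chi\Psi(u(w))}{|w|};|X|>\delta E\Bigr]=A(\Psi)+o(c).
\end{equation}

{\it The region $|X|\le\delta E$.} Here we use (\ref{dil}) to replace the singular weight by a smooth one. Let $q$ be either $\varrho$ or $\min(\varrho,\NN(h))$. Choose a smooth probability density $\varphi\lesssim1/\delta$ supported in $[-\delta,\delta]$, and put $J_\delta(Y)=J(u(\delta E+iY))$. We claim that
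\begin{equation}\label{inner}
\EE\Bigl[\frac{q\chi\Psi(u(w))}{|w|};|X|\le\delta E\Bigr]=2\,\EE\bigl[q\chi J_\delta(Y)\varphi(X/E)\bigr]+O(\sqrt\delta)(Q+c)+o(c).
\end{equation}

Define $U(X,Y)$ by $U=0$ for $X\le-\delta E$ and
\[
\partial_XU=\ind_{|X|\le\delta E}\frac{\Psi(u(w))}{2E|w|}-\frac{J_\delta(Y)}E\,\varphi(X/E).
\]
Since $\partial_Xu=1/(2E|w|)$, the first term has total integral $J_\delta(Y)$. So $U$ vanishes for $|X|\ge\delta E$. The primitive of the first term is $\int\Psi$ taken between $u(-\delta E+iY)$ and $u(w)$. As $|u|\lesssim1$ and $|Y\partial_Yu|\le1/(2E)$, we get $|U|+|Y\partial_YU|\lesssim1$. Consequently, for fixed $X$, the function
\[
F(q,\varrho,X)=q\,\chi(\varrho/M)\,U(X,\eta+\varrho^2)
\]
is $O(M)$ and has a bounded Lipschitz constant on the cone $0\le q\le\varrho$.

Apply (\ref{dil}) to $f(h)=F(q,\varrho,X)$. As functions of $h$, the quantities $q$ and $\varrho$ are homogeneous of degree one, and $X-E+h_{00}$ is homogeneous of degree two. Hence
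\[
\dot f=-2E(1+O(\delta))\,q\chi\,\partial_XU+O\bigl(\varrho\,\ind_{\varrho\le2M,\,|X|\le\delta E}\bigr).
\]
By (\ref{crude}), $-\EE\dot f$ is the difference of the two expectations in (\ref{inner}), up to $O(\delta)(Q+c)+o(c)$. It remains to bound the right side of (\ref{dil}). The range $|t|\le t_0$ contributes $o(c)$. For $|t|>t_0$ we take absolute values, and change first $X$ and then $(q,\varrho)$:
\[
|f(h+te_k)-f(h)|\lesssim\varrho\chi\,|U(X_{k,t},Y)-U(X,Y)|+\min\bigl(|t|s_k+|t|\NN(e_k),M\bigr)\ind_{|X_{k,t}|\le\delta E}.
\]
When $q=\varrho$ the term with $\NN$ is absent. The second summand contributes $O(\delta c)+o(c)$, by Lemma \ref{l8}c) and (\ref{elem}). For the first we may assume $\varrho\le2M$, so that $\av{|b_k|}\lesssim M/E$. Put
\[
V=\av{\int_{|t|\ge t_0}|U(X_{k,t},Y)-U(X,Y)|\frac{dt}{t^2}}.
\]

Suppose that $|X|\le2\delta E$, so that $|w|\lesssim\delta E$. Within distance $|w|/2$ of $X$ we have
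\[
|\partial_XU|\lesssim E^{-1}\bigl(|w|^{-1}+\delta^{-1}\bigr)\lesssim|w|^{-1}.
\]
So the increment of $U$ is at most a constant times
\[
\min\Bigl(1,\frac{t^2|g_{kk}|}{|w|}\Bigr)+\ind_{|tb_k|>|w|/8}+\frac{|tb_k|}E\Bigl(\frac1{|w|}+\frac1\delta\Bigr)\ind_{|tb_k|\le|w|/8}.
\]
We integrate in $t$ and use $|b_k|\log_+(|w|/(t_0|b_k|))\lesssim E(|b_k|+n^{-2})$. This gives
\[
V\lesssim\frac a{|w|^{1/2}}+\frac ME\Bigl(\frac1{|w|}+\frac1\delta\Bigr)\lesssim\frac{\sqrt\delta}{|w|}+o(1).
\]
By (\ref{crude}), this case contributes $O(\sqrt\delta\,Q)+o(c)$ to $\EE\varrho\chi V$.

Suppose that $|X|>2\delta E$. The increment of $U$ vanishes unless $|X_{k,t}|\le\delta E$. In that event either $|tb_k|\ge\delta E/4$ or $|X+t^2\Re g_{kk}|\le3\delta E/2$. Therefore
\[
V\lesssim\frac M{\delta E^2}+\frac{a\,\delta E}{|X|^{3/2}}\lesssim o(1/E)+\frac\delta E\max(|X|/E,\delta)^{-3/2}.
\]
By (\ref{crude}) and Lemma \ref{l8}a), this case contributes $O(\delta c)+o(c)$. We have proved (\ref{inner}).

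{\it Conclusion.} Take $q=\varrho$. By (\ref{ug}) and (\ref{crude}), we may replace $J_\delta(Y)$ by $J(\gamma(\varrho))$ in (\ref{inner}) at a cost $o(c)$. The part $\varrho<c$ is negligible here because $\PP(|X|\le\delta E)\to0$.

Now apply Lemma \ref{l8}b) with $\psi=J$. We have $2\int\varphi\,d\mu=1+O(\delta)$. The second integral in that lemma vanishes unless $r_k<0$, that is, unless $u_k>0$. On its support $|r_k|y^2=1+O(\delta)$, so $\gamma(y)=\beta_k+o(1)$. The factor $\chi(y/M)$ can be omitted, since $J(\gamma(y))=0$ for $y\ge1$. Finally, $2\int\varphi(1-\tau^2)\,d\tau/\tau=1+O(\delta)$. Adding (\ref{outer}) and using (\ref{crude}), we arrive at
\[
\EE\frac{\varrho\,\Psi(u(w))}{|w|}=A(\Psi)+A(J)+\av{s_k\ind_{u_k>0}J(\beta_k)}+O(\sqrt\delta)(Q+c)+o(c).
\]
The three main terms add up to $\av{s_kT_\ell\Psi(u_k)}$. The case $\Psi=1$, with $\delta$ small, shows that $Q\lesssim c$. Letting $\delta\to0$ then proves (\ref{rec}).

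Finally take $q=\min(\varrho,\NN(h))$. Since $\NN(h)\le\sum_k|h_k|\NN(e_k)$, the bound (\ref{elem}) gives
\[
\EE q\chi\lesssim E(\bar\NN+n^{-2})=o(c).
\]
So the region $|X|>\delta E$ and the expectation on the right of (\ref{inner}) both contribute $o(c)$. With (\ref{crude}) we get $\EE[q/|w|]=O(\sqrt\delta\,c)+o(c)$ for every small $\delta$. This is (\ref{rec2}), and the proof of Proposition \ref{p1} is complete.

\end{document}
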